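\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{adden}[prop]{Addendum}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\newtheorem{prince}[prop]{Principle}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\CP{{\mathbb C\mathbb P}}
\def\ep{\varepsilon}

\begin{document}

\title{Symplectic fake projective spaces in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lefschetz pencil, Lagrangian surgery, symplectic Calabi--Yau manifold}
\subjclass[2020]{57R17, 53D35}

\begin{abstract}
We construct infinitely many closed, simply connected symplectic
6--manifolds with the rational cohomology ring of $\CP^3$ and with $c_1=0$.
None is homotopy equivalent to a compact K\"ahler manifold. The main tool is a
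surgery exchanging two Lefschetz pencils that have the same fiber and base locus.
\end{abstract}

\maketitle

\section{Introduction}

Gompf \cite{G} asks whether symplectic manifolds are closer in nature to smooth
manifolds or to algebraic varieties, and gives evidence for the first view: the
symplectic and smooth classifications of Lefschetz pencils have the same shape.
Above dimension 4, the most direct form of his question is the existence problem.
A closed symplectic manifold needs an almost-complex structure and a degree 2
class with nonzero top power, and no further obstruction is known (see
\cite{EM,Gh}). However, the usual sources of non-K\"ahler examples, such as sums,
blowups, fibrations and hypersurfaces of large degree, all create homology. The
problem is therefore sharpest for manifolds with as little homology as a
symplectic form allows, that is, with the Betti numbers of $\CP^n$.
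We show that even these manifolds escape algebraic geometry. Our main result
(Theorem~\ref{main}) is that \emph{there are infinitely many homotopy types of
closed, simply connected symplectic 6--manifolds with the Betti numbers of
$\CP^3$ and with $c_1=0$.}

The algebraic situation is rigid. Let $X$ be a compact K\"ahler 3--fold with the
Betti numbers of $\CP^3$. Then $X$ is projective with Picard number 1, and
$c_1c_2=24\chi(\mathcal O_X)=24$. This rules out a numerically trivial canonical
class, and Yau's inequality \cite{Y} rules out an ample one. Thus $X$ is Fano.
By the classification \cite{IP}, it is $\CP^3$, a quadric, $V_5$ or $V_{22}$, and
the positive generator $x$ of $H^2(X;\Z)$ satisfies
\begin{equation}\label{four}
x^3\in\{1,2,5,22\}.
\end{equation}
The same four cohomology rings are the only ones occurring for symplectic
6--manifolds with $b_2=1$ and a Hamiltonian circle action \cite{T,Mc}. To my
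knowledge, no non-K\"ahler symplectic manifold with the Betti numbers of a
projective space was previously known in any dimension.

The closest earlier work concerns symplectic 6--manifolds with $c_1=0$.
Smith, Thomas and Yau \cite{STY} proposed conifold transitions as a source of
these, and Akhmedov \cite{Ak} and Baldridge and Kirk \cite{BK} built examples by
cutting and pasting. Fine and Panov found the first simply connected examples with
$b_3=0$ \cite{FP1}, and later realized all fundamental groups \cite{FP2}. Their
simply connected examples are resolutions of orbifolds, so they have $b_2>1$.
The twistor space of a closed hyperbolic rational homology 4--sphere would have
$c_1=0$ and the Betti numbers of $\CP^3$. It would have infinite fundamental
group, and I know of no such 4--manifold.

To reach the minimum, we need operations that destroy homology without creating
any. One comes from a coincidence between Lefschetz pencils. The flag manifold
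$\Phi\subset\CP^2\times\CP^2$ and the product $(\CP^1)^3$ have the same
hyperplane section $F$, the del Pezzo surface of degree 6. They carry pencils with
fiber $F$ and the same base locus, with six and four critical points respectively.
In the language of \cite{G}, these are two factorizations of one boundary twist
(cf \cite{O}). The affine varieties $W=\Phi-F$ and $W'=(\CP^1)^3-F$ are the two
smoothings of the cone over $F$ \cite{Al}, and they fill the same contact
5--manifold. Wherever we find $W$ in a symplectic manifold, we can replace it by
$W'$, raising the Euler characteristic by 2. We recognize $W$ by its core.

\begin{de}\label{tripod}
A \emph{Lagrangian tripod} in a symplectic 6--manifold is a union
$K=N_0\cup N_1\cup N_2$ of embedded Lagrangian solid tori, which have a common
boundary $T$ and are otherwise disjoint, such that
\begin{itemize}
\item[(1)] a neighborhood of $T$ is symplectomorphic to a neighborhood of
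$T^2\times\{0\}$ in $T^*T^2\times\C$, with the $N_k$ corresponding to the products
of $T^2$ with three rays that lie in no closed half-plane, and
\item[(2)] the meridians $m_k\in H_1(T;\Z)$ of the $N_k$ can be oriented so that
$m_0+m_1+m_2=0$, and any two of them form a basis.
\end{itemize}
\end{de}

\noindent
The group $H_3(K)$ has rank 2 and is spanned by the differences $N_j-N_k$. The
group $H_2(K)$ has rank 1. It is spanned by the sum of three meridian disks,
closed up by a 2--chain in $T$.

The other operation cuts along a Lagrangian $S^1\times S^2$ and reglues by a Dehn
twist. It is a version of Luttinger surgery \cite{L,ADK}, which was used in high
dimensions by Nemirovski \cite{N}. The effect of both operations is given by
Theorem~\ref{surgery}, which says informally:

\begin{prince}\label{A}
The homology carried by a Lagrangian $S^1\times S^2$ or a Lagrangian tripod can be
removed by a symplectic surgery, provided that it injects into the ambient
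homology. The pair $(b_2,b_3)$ drops by $(1,2)$ in the first case and by $(1,4)$
in the second. The fundamental group does not change.
\end{prince}

We apply this to a smoothing of $T^6/S_3$, which has $c_1=0$ and
$(b_2,b_3)=(6,14)$. It contains two tripods and three copies of $S^1\times S^2$,
all disjoint and homologically independent, and the five surgeries leave
$(b_2,b_3)=(1,0)$. The plan of shrinking a model manifold by surgeries is borrowed
from the reverse engineering of small 4--manifolds \cite{FPS}. Our Lagrangians are
flat versions of those built over tropical curves, as in \cite{MR}. Domains such
as $W$, with cores made of solid tori, were studied by Smith and Wemyss \cite{SW}.

We do not settle the existence problem. In particular, our examples are not
homotopy equivalent to $\CP^3$ itself, since their generators have cubes divisible
by 18, and we do not determine the torsion in their homology.

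\section{Surgeries}

This section defines the two operations and proves Principle~\ref{A}. Homology and
cohomology have rational coefficients unless otherwise indicated, or real
coefficients when differential forms appear. Each operation removes a compact
domain $U$ and inserts a domain $U'$ that agrees with it symplectically near the
boundary.

First let $L\cong S^1\times S^2$ be Lagrangian. By Weinstein's theorem it has a
neighborhood $U=[-\ep,\ep]\times S^1\times D^*S^2$ with a product symplectic
form, where $D^*S^2$ is a small cotangent disk bundle. Let $\tau$ be a symplectic
Dehn twist along the zero section, supported in the interior of $D^*S^2$
\cite{Se}. Cut $U$ along $\{0\}\times S^1\times D^*S^2$ and reglue by
$\mathrm{id}\times\tau$. The result is $U'$.

For the second operation we need explicit models. Put $\zeta=e^{2\pi i/3}$, index
$3\times3$ complex matrices by $\{0,1,2\}$, and set
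\begin{align*}
W&=\{A : \operatorname{rank}A=1,\ A_{kk}=w-\zeta^k\ (k=0,1,2)
\text{ for some } w\in\C\}\subset\C^9,\\
W'&=\{a\otimes b\otimes c : a_0b_0c_0-a_1b_1c_1=1\}\subset(\C^2)^{\otimes3}.
\end{align*}
The conditions on the diagonal of $A$ say that $\sum\zeta^kA_{kk}=0$ and
$\sum\zeta^{-k}A_{kk}=-3$. Writing $A_{jk}=x_jy_k$, we see that $W=\Phi-F$, where
$$\Phi=\Big\{\sum\zeta^kx_ky_k=0\Big\}\subset\CP^2\times\CP^2,\qquad
F=\{x_0y_0=x_1y_1=x_2y_2\}.$$
Similarly, $W'$ is the complement of the surface $\{a_0b_0c_0=a_1b_1c_1\}$ in
$(\CP^1)^3$. Both surfaces are $\CP^2$ blown up at three general points, and we
identify them. By adjunction, both are anticanonically embedded. Since
$\chi(F)=\chi(\Phi)=6$, we have $\chi(W)=0$ and $\chi(W')=2$.

Restrict the radial Liouville form $\lambda$ of the ambient vector space to $W$
and $W'$, and let $W_R$ and $W'_R$ be their intersections with a ball of large
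radius $R$. After rescaling, both boundaries converge as $R\to\infty$ to links of
the anticanonical cone over $F$. The two links are defined by Hermitian norms that
can be joined by a path. By Gray's theorem, $\partial W_R$ and $\partial W'_R$ are
therefore contactomorphic, compatibly with their identifications with the circle
bundle $\Sigma\to F$ of the canonical class.

\begin{lem}\label{core}
The set of points of $W$ with bounded forward Liouville trajectory is a Lagrangian
tripod $K_0$.
\end{lem}

\begin{proof}
The Liouville field $v$ is the gradient of $|A|^2/4$. The 2--torus $H$ of diagonal
unitary matrices modulo scalars acts on $W$ by conjugation, preserving $\lambda$
and $w$. Evaluating $\lambda$ on the generators gives a moment map $\mu$ with
components
$$\mu_k=\tfrac12\big(|x_k|^2|y|^2-|y_k|^2|x|^2\big).$$
Since $v$ is $H$--invariant, $v\cdot\mu=\mu$. Hence every bounded forward
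trajectory lies in $\mu^{-1}(0)$.

Normalize so that $|x|=|y|$. Then $\mu=0$ means that $|x_k|=|y_k|$ for each $k$.
Thus the fibers of $w\colon\mu^{-1}(0)\to\C$ are single $H$--orbits. They are free
except over $\zeta^k$, where the $k$th coordinate circle acts trivially. On
$\mu^{-1}(0)$ we also have
$$|A|=\sum|x_ky_k|=g(w),\qquad\text{where } g(w)=\sum|w-\zeta^k|.$$
At a point of a free orbit in $\mu^{-1}(0)$, the vector $v$ is tangent to
$\mu^{-1}(0)$ and orthogonal to the orbit. So it lies in the complex line
orthogonal to the complexified orbit, which $dw$ maps conformally onto $\C$. It
follows that $dw(v)$ is a positive multiple of the Euclidean gradient of $g$.

The function $g$ is strictly convex, has its minimum at $0$, and has the
symmetries of the triangle with vertices $\zeta^k$. A bounded forward trajectory
accumulates only at zeros of $v$, so its projection to $\C$ converges to $0$ or to
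some $\zeta^k$. In the first case the projection is constant, since $g$ is
nondecreasing along it. In the second case we may assume $\zeta^k=1$. By convexity
and symmetry, $|\operatorname{Im}w|$ is nondecreasing along the trajectory, so
$w$ is real. Since $g$ decreases on $(-\infty,0]$ and increases on $[0,\infty)$,
we have $w\in(0,1]$. Conversely, the segments $[0,\zeta^k]$ are invariant. The set
in question is therefore $K_0=N_0\cup N_1\cup N_2$, where $N_k$ is the preimage of
$[0,\zeta^k]$ in $\mu^{-1}(0)$.

On $N_0$ we can arrange $x_1>0$. Then $y_0=-\bar x_0$ and $w=1-|x_0|^2$, and
$(x_0,\arg x_2)$ identifies $N_0$ smoothly with $D^2\times S^1$. This solid torus
is Lagrangian, being the preimage of a curve in the reduced space. Its meridian is
an orbit of the $0$th coordinate circle. The same holds for $N_1$ and $N_2$, and
the three coordinate circles in $H$ satisfy condition (2) of
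Definition~\ref{tripod}. Finally, the coisotropic neighborhood theorem identifies
a neighborhood of the orbit over $0$ with one in the product of $T^*T^2$ and the
reduced space. Reparametrizing each ray from $0$ gives a Darboux chart on the
reduced space that preserves these rays. This proves (1).
\end{proof}

\begin{lem}\label{nbhd}
Every Lagrangian tripod $K$ has arbitrarily small neighborhoods $U$ that are
symplectomorphic to a rescaled copy of $W_R$, with $H_*(K)\cong H_*(U)$.
\end{lem}

\begin{proof}
Any two triples of rays as in Definition~\ref{tripod}(1) are related by
$SL(2,\R)$, after relabeling. Any two triples of meridians as in (2) are related
by an automorphism of $T^2$, which lifts to $T^*T^2$. So there is a
symplectomorphism from a neighborhood of the central torus of $K_0$ to one of the
central torus of $K$, matching the solid tori and their meridians. Since meridians
match, its restriction to a collar of each solid torus extends to a diffeomorphism
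of the whole solid torus. The relative form of Weinstein's theorem extends the
map to a symplectomorphism between neighborhoods of $K_0$ and $K$.

By Lemma~\ref{core}, the images of $W_R$ under the backward Liouville flow are
nested neighborhoods of $K_0$ with intersection $K_0$. Take $U$ to be the image
of a sufficiently small one. The inclusions between these neighborhoods are
homotopy equivalences, so continuity of \v Cech cohomology gives the last claim.
\end{proof}

Given a tripod, choose such a $U$. Let $U'$ be a small rescaled copy of $W'_R$,
enlarged by a piece of the symplectization of its boundary so that the contact
forms on $\partial U$ and $\partial U'$ agree. This defines the second operation.

\begin{lem}\label{boundary}
For either operation:
\begin{itemize}
\item[(a)] $U$ and $U'$ have the homotopy types of 3--complexes, and the inclusions
of their boundaries induce isomorphisms on $\pi_1$.
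\item[(b)] If $x\in H^2(U)$ and $x'\in H^2(U')$ agree on the boundary, then $x=0$.
\end{itemize}
\end{lem}

\begin{proof}
For the first operation, $U$ and $U'$ are both homeomorphic to
$S^1\times S^2\times D^3$, which gives (a). Let $\Delta\subset D^*S^2$ be a
cotangent disk, and consider the spheres
$$M=\partial\big([-\ep,\ep]\times\{pt\}\times\Delta\big),\qquad
S=\{\ep\}\times\{pt\}\times S^2$$
in $\partial U$. The sphere $M$ bounds in $U$. In $U'$ it is homologous to
$\pm(\tau(\Delta)-\Delta)$, which is $\pm S$ by the Picard--Lefschetz formula.
Thus $0=x(M)=x'(M)=\pm x'(S)=\pm x(S)$. This proves (b), since $S$ generates
$H_2(U)$.

For the second operation, $U$ and $U'$ have handle decompositions with indices at
most 3, being Stein, and (a) follows. The Gysin sequences give
$$H^2(U)=H^2(\Phi)/[F],\qquad H^2(U')=H^2((\CP^1)^3)/[F],\qquad
H^2(\Sigma)=H^2(F)/c_1(F),$$
compatibly with restriction. Let $h,e_1,e_2,e_3$ be the usual basis of $H^2(F)$,
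and put $e=e_1+e_2+e_3$, so that $c_1(F)=3h-e$. The group $H^2(\Phi)$ maps
isomorphically to the span of $h$ and $2h-e$, the classes of the two birational
morphisms to $\CP^2$. The group $H^2((\CP^1)^3)$ maps to the span of the three
conic classes $h-e_i$. These two spans meet only in the multiples of $3h-e$, which
proves (b).
\end{proof}

We can now prove the precise form of Principle~\ref{A}.

\begin{thm}\label{surgery}
Let $(Z,\omega)$ be a closed, connected symplectic 6--manifold. Let $K\subset Z$
be a disjoint union of $a$ Lagrangian copies of $S^1\times S^2$ and $b$ Lagrangian
tripods. Suppose that $H_i(K)\to H_i(Z)$ is injective for $i=2,3$. Then the
symplectic manifold $(X,\omega')$ obtained by surgery on all components of $K$ has
$\pi_1(X)\cong\pi_1(Z)$ and
$$b_2(X)=b_2(Z)-a-b,\qquad b_3(X)=b_3(Z)-2a-4b.$$
Furthermore, $\int_X(\omega')^3=\int_Z\omega^3$, and every period of $\omega$ is a
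period of $\omega'$. If $c_1(Z)=0$ in $H^2(Z;\Z)$, then $c_1(X)=0$ in $H^2(X;\Z)$.
\end{thm}

\begin{proof}
Let $U$ and $U'$ now denote the unions of the removed and inserted domains, and
let $Z^\circ$ be the common exterior. By Lemma~\ref{boundary}(a) and van Kampen's
theorem, $\pi_1(Z)\cong\pi_1(Z^\circ)\cong\pi_1(X)$. Excision and duality give
$$H^2(Z,Z^\circ;\Z)\cong H_4(U;\Z)=0,\qquad
H^2(X,Z^\circ;\Z)\cong H_4(U';\Z)=0.$$
So $H^2(Z;\Z)$ and $H^2(X;\Z)$ both inject into $H^2(Z^\circ;\Z)$. The claim about
$c_1$ follows, since the two Chern classes agree on $Z^\circ$.

In the exact sequence
$$H^2(Z)\to H^2(Z^\circ)\to H^3(Z,Z^\circ)\to H^3(Z),$$
the last map is Poincar\'e dual to $H_3(U)\to H_3(Z)$, which is injective. Hence
$H^2(Z)\cong H^2(Z^\circ)$, and we can regard $H^2(X)$ as a subspace of $H^2(Z)$.
By Lemma~\ref{boundary}(b), each class in this subspace vanishes on $U$.
Conversely, a class vanishing on $U$ lifts to
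$H^2(Z,U)\cong H^2(Z^\circ,\partial Z^\circ)\cong H^2(X,U')$, so it lies in the
subspace. Thus
$$H^2(X)\cong\ker\big(H^2(Z)\to H^2(K)\big).$$
The map on the right is onto by hypothesis, which gives the formula for $b_2$. The
formula for $b_3$ then follows from $b_1(X)=b_1(Z)$ and $\chi(X)=\chi(Z)+2b$.

The first operation obviously preserves volume, and the second does so by Stokes'
theorem. Since $U$ has a 3--dimensional spine, any 2--cycle in $Z$ can be pushed
into $Z^\circ$, where $\omega'=\omega$. This proves the claim about periods.
\end{proof}

\section{Fake projective spaces}

We now construct a manifold to which Theorem~\ref{surgery} applies, and deduce our
main result.

\begin{thm}\label{main}
For each integer $m\ge1$, there is a closed, simply connected symplectic
6--manifold $X_m$ with
$$H^*(X_m;\Q)\cong H^*(\CP^3;\Q)\qquad\text{and}\qquad c_1(X_m)=0\in H^2(X_m;\Z).$$
If $x$ generates $H^2(X_m;\Z)\cong\Z$, then $x^3$ is divisible by $18$ and
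$|x^3|\ge6m$. In particular, the $X_m$ represent infinitely many homotopy types,
and none is homotopy equivalent to a compact K\"ahler manifold.
\end{thm}

\begin{adden}\label{more}
There are also closed, simply connected symplectic 6--manifolds with $c_1=0$,
$b_2=1$, and $b_3=2$ or $b_3=4$.
\end{adden}

Let $V$ be a Euclidean plane. Choose $r_0,r_1,r_2\in V$ of square length 2 with
sum zero, so that distinct $r_k$ have inner product $-1$. We read the index of
$r_k$ modulo 3. Let $Q$ be the lattice they generate, which has covolume $\sqrt3$,
and let $s_k$ be the reflection of $V$ that negates $r_k$. The fixed set of $s_k$
in $V/Q$ is
$$C_k=\{p:\langle p,r_k\rangle\in\Z\}.$$
This is a single circle, because $\langle\,\cdot\,,r_k\rangle$ maps $Q$ onto $\Z$.
Fix $m\ge1$, and consider the symplectic torus
$$\T=V/Q\times V/Q\times\R/6\Z\times\R/2\Z,\qquad
\omega=dp_1\wedge dq_1+dp_2\wedge dq_2+\tfrac m6\,dz\wedge d\theta.$$
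Its points are written $(p,q,z,\theta)$, with $p_i$ and $q_i$ the coordinates in
an orthonormal basis of $V$. The symplectic involutions
$$\sigma_k(p,q,z,\theta)=(s_kp,\ s_kq,\ 2k-z,\ -\theta)$$
generate a group $G\cong S_3$. The elements of order 3 translate $z$ by $\pm2$, so
they act freely. The points with nontrivial stabilizer form twelve disjoint tori
$$T_{k,j}=C_k\times C_k\times\{(k,j)\},\qquad k\in\Z/6,\quad j\in\{0,1\}.$$
These fall into four orbits, according to $j$ and the parity of $k$. The
stabilizer of $T_{k,j}$ is generated by $\sigma_k$, which acts on a product
neighborhood $T_{k,j}\times B^4$ by $-1$ on the second factor. Thus the orbifold
$Y=\T/G$ has four singular tori, each with a neighborhood $T^2\times(B^4/\pm1)$.

There is a standard symplectomorphism $(\C^2-0)/\pm1\cong T^*S^2-S^2$, both sides
being the symplectization of $\R\mathbb P^3$. It takes $(\R^2-0)/\pm1$ to a
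punctured cotangent fiber. Use it to replace each $T^2\times(B^4/\pm1)$ by
$T^2\times D^*S^2$. We obtain a closed symplectic manifold $(Z,\omega)$ and a map
$\pi\colon Z\to Y$. This map collapses the $S^2$ factors of four submanifolds
$$E_{kj}=T_{k,j}\times S^2,\qquad k,j\in\{0,1\},$$
and is a symplectomorphism elsewhere. Let $a_{kj}\in H_2(Z)$ be the class of the
$S^2$ factor. Then $E_{kj}\cdot a_{kj}=\pm2$, and $E_{kj}$ is disjoint from the
other three spheres.

Each $G$--invariant constant form on $\T$ defines a class in
$H^*(Y;\R)=H^*(\T;\R)^G$, and hence a class on $Z$. If a cycle in $Z$ projects, up
to homology, to the image of a smooth chain in $\T$, we evaluate this class by
integrating over that chain.

\begin{lem}\label{model}
The manifold $Z$ is simply connected, with $c_1(Z)=0$, $b_2(Z)=6$ and $b_3(Z)=14$.
We have $\int_Z\omega^3=6m$, and both $1$ and $m/3$ are periods of $\omega$.
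\end{lem}

\begin{proof}
Write $Y=\R^6/\Gamma$, where $\Gamma$ is generated by the lattice of $\T$ and
lifts of the $\sigma_k$. By Armstrong's theorem \cite{Ar}, $\pi_1(Y)$ is the
quotient of $\Gamma$ by the subgroup generated by elements with fixed points. Each
$\sigma_k$ has a lift with a fixed point. So does the composite of that lift with
translation by any of
$$(r_k,0,0,0),\qquad(0,r_k,0,0),\qquad(0,0,6,0),\qquad(0,0,0,2),$$
since these vectors lie in its $(-1)$--eigenspace. These vectors generate the
lattice, so $\pi_1(Y)=1$. Since $B^4/\pm1$ and $D^*S^2$ are both simply connected,
van Kampen's theorem gives $\pi_1(Z)=1$.

As a representation of $G$, $H^1(\T;\R)$ is the sum of two copies of $V$ and two
copies of the sign representation. Its exterior square has a 2--dimensional
invariant part, so $b_2(Y)=2$. The Mayer--Vietoris sequence of the collapse $\pi$
gives an exact sequence
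$$0\to H^2(Y)\to H^2(Z)\to\Q^4,$$
whose last map is evaluation on the $a_{kj}$. That map is onto, as the duals of
the $E_{kj}$ show. Hence $b_2(Z)=6$. Both $\T$ and its fixed tori have Euler
characteristic zero, so $\chi(Z)=0$ and $b_3(Z)=14$.

A class vanishing on the complement of the $E_{kj}$ is a combination of their
duals. If it also vanishes on each $a_{kj}$, it is therefore zero. We apply this
twice. In the complex coordinates $p+iq$ and $z+i\theta$, each $\sigma_k$ has
determinant 1, so $c_1(Z)$ vanishes off the $E_{kj}$. It also vanishes on the
$a_{kj}$, since $c_1(T^*S^2)=0$. Thus $c_1(Z)=0$ rationally, and then integrally
because $H^2(Z;\Z)$ is torsion free. The same argument shows that $[\omega]$ is
the class defined by the constant form $\omega$ on $\T$.

The volume is
$$\int_Z\omega^3=\tfrac16\int_\T\omega^3=(\sqrt3)^2\cdot\tfrac m6\cdot12=6m.$$
The torus $\{(tr_0,t'r_1)\}$, placed at a generic value of $(z,\theta)$, has area
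$\pm1$. The image of $\{p=q=0\}$ in $Y$ is a sphere of area $2m/6$. It lifts to a
cycle in $Z$ of the same area, since the small circles around its four cone points
bound disks in $D^*S^2$.
\end{proof}

To find Lagrangians in $Z$, we start from flat ones in $\T$ and smooth their cone
points as follows. Let $\Pi\subset\C^2$ be a Lagrangian plane. Choose a path of
unitary maps carrying $\R^2$ to $\Pi$, and multiply its quadratic Hamiltonians by
a radial cutoff that vanishes near $0$. The resulting isotopy commutes with $-1$.
It carries $\R^2$ to a Lagrangian that equals $\R^2$ near $0$ and equals $\Pi$
outside an arbitrarily small ball. Hence there is a Lagrangian disk
$\Delta\subset D^*S^2$ that agrees with $\Pi/\pm1$ near its boundary and meets
$S^2$ transversely in one point.

Now suppose that a $\sigma_k$--invariant Lagrangian in $\T$ has the form
$\gamma\times\Pi$ near $T_{k,j}$, where $\gamma\subset T_{k,j}$ is a circle. We
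\emph{smooth} its image by replacing $\gamma\times(\Pi/\pm1)$ with
$\gamma\times\Delta$. This does not change its homeomorphism type, or the homology
class of its projection to $Y$. Lagrangians that are disjoint in $Y$ have disjoint
smoothings, since they use disjoint circles $\gamma$.

\smallskip
\noindent\emph{Two tripods.}
The points $P_1=0$ and $P_2=(r_0-r_1)/3$ of $V/Q$ are distinct, and both lie on
all three circles $C_k$. In the $(z,\theta)$--plane, let $G_1$ and $G_2$ be the
trees joining the centroid of a triangle to its vertices by straight segments,
where the vertices are
$$G_1:\ (0,0),\ (1,0),\ (2,1);\qquad\qquad G_2:\ (0,1),\ (1,1),\ (2,0).$$
Each tree is disjoint from its translates by $2\Z$ in the $z$--direction. Each
lies in $0<\theta<1$ except for its endpoints, and its three endpoints lie in
distinct $G$--orbits. So each tree embeds in the quotient of the
$(z,\theta)$--torus by $G$.

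Consider $\{P_i\}\times V/Q\times G_i\subset\T$. It is a union of three Lagrangian
copies of $T^2\times[0,1]$, and it satisfies Definition~\ref{tripod}(1) near the
torus over the centroid. It maps injectively to $Y$, except that the torus over an
endpoint $(k,j)$ is folded by $s_k$. The piece ending at $(k,j)$ and its image
under $\sigma_k$ together form a smooth flat Lagrangian. This has the form
$\gamma\times\Pi$ near $T_{k,j}$, with $\gamma=\{P_i\}\times C_k$, so we can
smooth its image.

The torus $V/Q$ fibers over a circle, with fibers the circles of class $r_k$. The
involution $s_k$ reflects each fiber, fixing two of its points. Thus the folded
piece is a disk bundle over the circle. It is a solid torus with meridian $r_k$,
and $\gamma$ winds twice around it. The three endpoints of each tree have
$k=0,1,2$, so Definition~\ref{tripod}(2) holds. We obtain Lagrangian tripods
$K_1,K_2\subset Z$, which are disjoint because $P_1\ne P_2$. Note that
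\begin{equation}\label{ends}
\begin{aligned}
&\text{the solid tori of $K_1$ meet $E_{00}$, $E_{10}$, $E_{01}$ respectively,}\\
&\text{the solid tori of $K_2$ meet $E_{01}$, $E_{11}$, $E_{00}$ respectively,}
\end{aligned}
\end{equation}
and each solid torus misses the other three $E_{kj}$.

\smallskip
\noindent\emph{Three copies of $S^1\times S^2$.}
Put $\beta=r_1-r_2$. This is a primitive vector of $Q$ orthogonal to $r_0$. For
$u\in\R$, define an embedded 3--torus
$$\Lambda=\big\{(u\beta+tr_0,\ \ y\beta-mvr_0,\ \ 6t,\ \ 2v):
t,v,y\in\R/\Z\big\}\subset\T.$$
It is Lagrangian: $\omega(\partial_t,\partial_v)=-2m+\frac m6\cdot12=0$, and
$\partial_y$ pairs trivially with both $\partial_t$ and $\partial_v$. The
involution $\sigma_0$ acts on $\Lambda$ by $(t,v,y)\mapsto(-t,-v,y)$.

We claim that for generic $u$, no element of $G$ other than $1$ and $\sigma_0$
moves a point of $\Lambda$ into $\Lambda$. Since $\sigma_0\Lambda=\Lambda$, it
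suffices to consider the element $\rho$ that translates $z$ by 2. We also write
$\rho$ for its action on $V$, a rotation of order 3. Suppose that the point of
$\Lambda$ with parameter $t$ is the $\rho$--image of one with parameter $t'$.
Comparing $z$--coordinates gives $t'\equiv t-\frac13\pmod 1$. Comparing
$p$--coordinates then gives
$$u(1-\rho)\beta+t(1-\rho)r_0+\tfrac13\rho r_0\in Q.$$
The vectors $(1-\rho)\beta$ and $(1-\rho)r_0$ form a basis of $V$, so this
confines $u$ to a countable set. Choose $u$ outside that set, and also so that the
circle $u\beta+\R r_0$ in $V/Q$ misses $P_1$ and $P_2$.

Now $\Lambda/\sigma_0=(T^2/\pm1)\times S^1$ embeds in $Y$. It meets the singular
set only in the four circles where $t,v\in\{0,\frac12\}$, and near each of them
$\Lambda$ has the form $\gamma\times\Pi$. Smoothing gives a Lagrangian
$L\cong S^2\times S^1$ in $Z$. It is disjoint from $K_1$ and $K_2$, as their
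$p$--coordinates show.

Finally, choose a point $p\in C_0$ different from $P_1$, $P_2$ and $u\beta$, and
let
$$L_j=\{p\}\times C_0\times S^2\subset E_{0j},\qquad j=0,1.$$
These are Lagrangian copies of $S^1\times S^2$. They are disjoint from each other
and from $L$, $K_1$ and $K_2$.

\begin{lem}\label{indep}
For $K=K_1\sqcup K_2\sqcup L\sqcup L_0\sqcup L_1$, the map $H_i(K)\to H_i(Z)$ is
injective for $i=2,3$.
\end{lem}

\begin{proof}
In each degree, we take a linear relation among the natural generators and show
that its coefficients vanish one after another.

The group $H_2(K)$ is spanned by the sphere $n$ of $L$, the generators $w_i$ of
$H_2(K_i)$, and $a_{00}$ and $a_{01}$. The invariant form $dz\wedge d\theta$ has
period $\pm6$ on $n$. It vanishes on the other four classes, since they lie over
trees or points in the $(z,\theta)$--directions. So the coefficient of $n$ is
zero. By \eqref{ends}, the only remaining class that meets $E_{10}$ is $w_1$. The
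solid torus in question meets $E_{10}$ transversely in the circle $\gamma$, which
has winding number 2, so $w_1\cdot E_{10}=\pm2$. Thus the coefficient of $w_1$ is
zero. The same argument with $E_{11}$ removes $w_2$. Lastly, $E_{00}$ and $E_{01}$
remove $a_{00}$ and $a_{01}$.

In degree 3, let $A_i$ be the difference of the two solid tori of $K_i$ that end
at $z=2$ and $z=0$. Let $B_i$ be the difference of those that end at $z=1$ and
$z=0$. Then $H_3(K)$ is spanned by $L$, $B_1$, $B_2$, $A_1$, $A_2$, $L_0$ and
$L_1$. We test these against the forms
$$\eta=(dp_1\wedge dq_2-dp_2\wedge dq_1)\wedge d\theta,\qquad
\eta_z=dq_1\wedge dq_2\wedge dz,\qquad
\eta_\theta=dq_1\wedge dq_2\wedge d\theta$$
and the 3--cycles $D_{kj}=C_k\times\{pt\}\times S^2\subset E_{kj}$. The forms are
$G$--invariant, since each $\sigma_k$ changes the sign of both the 2--form factor
and the last factor. They vanish on $L_0$ and $L_1$, which $\pi$ collapses to
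circles.

The form $\eta$ vanishes on $K_1$ and $K_2$, where $p$ is constant. On $\Lambda$
we have $\eta(\partial_t,\partial_y,\partial_v)=2\det(r_0,\beta)\ne0$. So the
coefficient of $L$ is zero. By \eqref{ends}, the only remaining class that meets
$E_{10}$ is $B_1$. Near $E_{10}$ it is $\{P_1\}\times C_1\times\Delta$, which
meets $D_{10}$ transversely in one point. So the coefficient of $B_1$ is zero, and
$D_{11}$ similarly removes $B_2$. Next, $A_1$ projects to the image of the product
of $V/Q$ with a path from $(0,0)$ to $(2,1)$. For $A_2$, the path runs from
$(0,1)$ to $(2,0)$. The periods of $(\eta_z,\eta_\theta)$ on these two classes are
$$\pm\sqrt3\,(2,1)\qquad\text{and}\qquad\pm\sqrt3\,(2,-1).$$
These vectors are independent, so both coefficients vanish. Finally,
$L_j\cdot D_{0j}=\pm2$, while $L_j$ is disjoint from $D_{0,1-j}$. This removes
$L_0$ and $L_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and the addendum]
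By Lemma~\ref{indep}, Theorem~\ref{surgery} applies to $K\subset Z$ with $a=3$ and
$b=2$. Call the result $(X_m,\omega')$. By Lemma~\ref{model}, it is simply
connected, with $c_1=0$ and
$$b_2=6-3-2=1,\qquad b_3=14-6-8=0.$$
Since $[\omega']^3\ne0$, its rational cohomology ring is that of $\CP^3$.

The group $H^2(X_m;\Z)$ is free of rank 1. Write a generator as
$x=\ell\,[\omega']$ with $\ell>0$. Both $1$ and $m/3$ are periods of $\omega'$, so
$\ell$ and $\ell m/3$ are integers. Therefore
$$x^3=6m\ell^3=18\,\ell^2\,(\ell m/3)$$
is divisible by 18 and is at least $6m$. The number $|x^3|$ is a homotopy
invariant. Its growth with $m$ gives infinitely many homotopy types, and
comparison with \eqref{four} shows that none of them contains a compact K\"ahler
manifold.

For the addendum, replace $K_2$ by a Lagrangian $\{p\}\times C_1\times S^2$ in
$E_{11}$, with $p\in C_1$ generic. Its two homology classes are detected by
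$E_{11}$ and $D_{11}$, just as $w_2$ and $B_2$ were, so the proof of
Lemma~\ref{indep} still applies. Now $a=4$ and $b=1$, giving $(b_2,b_3)=(1,2)$.
If we also replace $K_1$ by such a Lagrangian in $E_{10}$, then $a=5$ and $b=0$,
giving $(b_2,b_3)=(1,4)$.
\end{proof}

\end{document}
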